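\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{assump}[thm]{Assumption}
\newtheorem{remarks}[thm]{Remarks}
\numberwithin{equation}{section}

\title[Many-body thresholds]{Threshold asymptotics of the resolvent for atoms and other many-body systems with slowly decaying potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a limiting absorption principle, and a complete asymptotic expansion of the resolvent in weighted spaces, at every threshold of every neutral atom and positive ion. The number of fragments released at the threshold is arbitrary, and no spectral hypothesis is made. The same holds for neutral and positive molecules with fixed nuclei, for any Coulomb system at a threshold whose fragments are all charged, and at all thresholds of many-body systems whose pair potentials decay slowly and have a positive virial at infinity. An eigenvalue at such a threshold has finite multiplicity, and its eigenfunctions decay at least like a stretched exponential. The main tool is a Mourre estimate that holds at the threshold itself.
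\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and statement of results}

This paper concerns the resolvent $R(z)=(H-z)^{-1}$ of a many-body Schr\"odinger operator as $z$ approaches a threshold, that is, an energy at which the system can fall apart into bound fragments at rest. Away from thresholds and eigenvalues the resolvent has boundary values \cite{Mo,PSS}, and they are smooth \cite{JMP}. Eigenfunctions with non-threshold energy decay exponentially \cite{FH2}. These facts rest on the Mourre estimate, whose constant vanishes at a threshold.

For two bodies the only threshold is zero. It is analysed in \cite{JK} for rapidly decaying potentials and in \cite{Ya,Na,FS} for slowly decaying ones; see also \cite{Ri,Su,IT}. Fournais and Skibsted \cite{FS} obtained a complete expansion for potentials with a positive virial at infinity, and they proposed the many-body problem as a further goal. Progress on that problem has centred on \emph{two-cluster} thresholds, which are studied in \cite{Wa} and, in great detail, in the monograph of Skibsted and Wang \cite{SW}. There the operator can be reduced to an effective one-body operator. Zero energy is also accessible for systems in which the commutator with the generator of dilations has a sign, such as repulsive ones \cite{La,BM}. We know of no limiting absorption principle at a negative threshold where three or more fragments separate, for instance at the double ionization threshold of lithium. That threshold is embedded in the continuous spectrum, it is a limit of other thresholds, and the reduced problem is again a many-body problem.

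Our aim is to treat thresholds with any number of fragments. We assume only that the fragments exert long-range forces on each other. At such a threshold $\lambda$ we show that, in weighted spaces,
\begin{equation}\label{eq:expansion}
R(\lambda+\zeta)\sim-\frac{P}{\zeta}+\sum_{j=0}^\infty R_j\zeta^j
\quad\text{as }\zeta\to0,\quad 0\le\arg\zeta\le\theta<\pi .
\end{equation}
Here $P$ is the eigenprojection of $H$ at $\lambda$, and it has finite rank. Thus there are no resonances, fractional powers or logarithms.

The mechanism is easiest to see for Coulomb forces. If $A$ generates the dilations, then
\[
i[H,A]-(H-\lambda)=p^2+\lambda .
\]
For $\lambda=0$ the right side is positive, though not bounded away from zero. For $\lambda<0$ it has no sign. On a product of bound states of total energy $\lambda$, however, the virial theorem says that the internal kinetic energy cancels $\lambda$ on average. What remains is the kinetic energy of the relative motion of the fragments. We shall make this cancellation exact by changing $A$ so that it no longer dilates the fragments themselves.

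We now describe the setting. Consider $N+1$ particles in $\R^d$, $N\ge1$, with positions $x_0,\dots,x_N$ and masses $m_j>0$. The configuration space is $X=\{\sum m_jx_j=0\}$, with the Euclidean structure given by $\sum2m_j|x_j|^2$. We allow $m_0=\infty$, in which case $X=\{x_0=0\}$. For a pair $\beta=(ij)$ put $y_\beta=x_i-x_j$. The Hamiltonian is
\[
H=p^2+\sum_\beta V_\beta(y_\beta)\quad\text{on }L^2(X),\qquad p=-i\nabla .
\]
A cluster decomposition $a$ is a partition of the set of particles. We write $a\le b$ if $a$ refines $b$, and $\beta\le a$ if the pair $\beta$ lies in one cluster of $a$. The finest and the coarsest decomposition are $a_{\min}$ and $a_{\max}$. Let $X_a=\{y_\beta=0\text{ for all }\beta\le a\}$ and $X^a=X_a^\perp$, and split $x=x^a+x_a$ and $p=p^a+p_a$ accordingly. Then
\[
H=H^a+p_a^2+I_a,\qquad H^a=(p^a)^2+\sum_{\beta\le a}V_\beta,\qquad I_a=\sum_{\beta\not\le a}V_\beta .
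\]
The operator $H^a$ acts on $L^2(X^a)$, and $H^{a_{\min}}=0$ on ${\mathbb C}$. The \emph{thresholds} are the eigenvalues of the operators $H^a$, $a\ne a_{\max}$.

Throughout the paper $\lambda$ is a fixed real number, and the following is in force.

\begin{assump}\label{assump}
One of the conditions (A) and (C) holds.
\begin{itemize}
\item[(A)] The dimension $d\ge1$ is arbitrary, the $V_\beta$ are real and smooth, and for some $\mu\in(0,2)$ and $C>0$
\begin{gather*}
|\partial^\alpha V_\beta(y)|\le C_\alpha\jb y^{-\mu-|\alpha|}\quad\text{for all }\alpha,\\
-2V_\beta(y)-y\cdot\nabla V_\beta(y)\ge C^{-1}|y|^{-\mu}\quad\text{for }|y|\ge C .
\end{gather*}
\item[(C)] We have $d=3$ and $V_{ij}(y)=q_iq_j|y|^{-1}$ with real charges $q_j$. If $a\ne a_{\max}$ and $\lambda$ is an eigenvalue of $H^a$, then every cluster of $a$ has non-zero total charge.
\end{itemize}
\end{assump}

Here $\jb y=(1+|y|^2)^{1/2}$. Condition (A) is the condition of \cite{FS} on the smooth part of the potential, imposed on each pair. It places no restriction on $\lambda$.

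\begin{example}\label{ex:atom}
For a neutral atom or a positive ion we have $q_1=\dots=q_N=-1$ and $q_0=Z>N-1$. No proper subsystem is neutral. Hence (C) holds for \emph{every} $\lambda$, whether the nuclear mass is finite or infinite.
\end{example}

Our first result concerns the eigenprojection $P=1_{\{\lambda\}}(H)$.

\begin{thm}[Eigenfunctions]\label{thm:eigen}
The projection $P$ has finite rank. There is $\gamma>0$ such that every $u\in H^1_{\rm loc}(X)$ with
\begin{equation}\label{eq:class}
(H-\lambda)u=0,\qquad \jb x^{-1}u\in L^2,\qquad \jb x^{-1}x\cdot\nabla u\in L^2
\end{equation}
satisfies $e^{\jb x^\gamma}u\in L^2$. In particular this holds for all $u\in\Ran P$.
\end{thm}

For $0<\theta<\pi$ and $\rho>0$ let
\[
\Gamma_{\theta,\rho}=\{\zeta\in{\mathbb C}\mid 0<|\zeta|\le\rho,\ 0<\arg\zeta<\theta\}.
\]
Put $s_0=\frac12+\frac\mu4$ under (A) and $s_0=1$ under (C).

\begin{thm}[Limiting absorption principle]\label{thm:lap}
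For every $\theta\in(0,\pi)$ there is $\rho>0$ such that for all $s>s_0$ the function
\[
\zeta\mapsto\jb x^{-s}R(\lambda+\zeta)(1-P)\jb x^{-s}
\]
is bounded and uniformly H\"older continuous on $\Gamma_{\theta,\rho}$ in operator norm. Under {\rm(C)} it is also bounded for $s=1$.
\end{thm}

\begin{thm}[Iterated resolvents]\label{thm:iterated}
Let $\theta$ and $\rho$ be as in Theorem \ref{thm:lap}. For every $k\in{\mathbb N}$ there is $s$ such that
\[
\sup_{\zeta\in\Gamma_{\theta,\rho}}\big\|\jb x^{-s}R(\lambda+\zeta)^k(1-P)\jb x^{-s}\big\|<\infty .
\]
Consequently \eqref{eq:expansion} holds: there are operators $R_j$ such that for every $k$ and all sufficiently large $s$
\[
\Big\|\jb x^{-s}\Big(R(\lambda+\zeta)+\frac P\zeta-\sum_{j<k}R_j\zeta^j\Big)\jb x^{-s}\Big\|\le C|\zeta|^k,\qquad\zeta\in\Gamma_{\theta,\rho}.
\]
\end{thm}

The spectral density $E'(\lambda')=\pi^{-1}\Im R(\lambda'+i0)$ is therefore smooth up to the threshold from the right. Its limit $E'(\lambda+0)$ governs the time evolution.

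\begin{thm}[Local decay]\label{thm:decay}
\hfill
\begin{enumerate}[\normalfont(i)]
\item If $g\in C_0^\infty(\R)$ is supported sufficiently close to $\lambda$ and $s$ is sufficiently large, then as $|t|\to\infty$
\[
\Big\|\jb x^{-s}\Big(e^{-it(H-\lambda)}(g1_{(\lambda,\infty)})(H)-\frac{g(\lambda)}{it}E'(\lambda+0)\Big)\jb x^{-s}\Big\|=O(t^{-2}).
\]
\item For the systems of Example \ref{ex:atom} we have $E'(\lambda+0)\ne0$ at every $\lambda\ge\inf\sigma_{\rm ess}(H)$.
\end{enumerate}
\end{thm}

\begin{remarks}
\begin{enumerate}[\normalfont 1)]
\item All four theorems also hold, at every $\lambda$, for a molecule with fixed nuclei of total charge $Z>N-1$. This is shown in Appendix \ref{app:molecule}. The bounds and expansions pass to any symmetry subspace, in particular to fermions.
\item By Theorem \ref{thm:eigen}, every eigenvalue of a neutral atom or positive ion has finite multiplicity, and every eigenfunction decays faster than all powers. The theory of \cite{FH2} has to exclude thresholds. Theorem \ref{thm:lap} also recovers, in our setting, Perry's theorem \cite{Pe} that eigenvalues do not accumulate at a threshold from above.
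\item The approach from the left along the real axis must be excluded, as the hydrogen atom shows. The condition on the charges cannot be dropped from Theorem \ref{thm:iterated}, since the free resolvent on $\R^3$ contains $\zeta^{1/2}$. We prove nothing about thresholds with a neutral fragment; for two clusters these are covered by \cite{SW}.
\item Under (A) the exponent $s_0$ is the one found for two bodies in \cite{FS}. We do not claim that $s_0=1$ is optimal under (C), and we have not optimized the weights in Theorem \ref{thm:iterated}.
\item Theorem \ref{thm:decay} (ii) agrees with Wigner's prediction \cite{Wi} of a non-zero threshold value in an attractive Coulomb field. Individual break-up probabilities are predicted to involve irrational powers of the energy \cite{Wn}. Theorem \ref{thm:iterated} shows that no such power survives in the total spectral density.
\end{enumerate}
\end{remarks}

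Behind these results is a Mourre estimate at the threshold, Theorem \ref{thm:mourre}. It has the form
\begin{equation}\label{eq:intro-mourre}
\jb{w,(i[H,G]-\tau(H-\lambda))w}\ge C^{-1}\tn{(1-P)w}^2-C\|(H-\lambda)w\|_{-1}^2 .
\end{equation}
Here $0<\tau<2$, and $G$ differs from $A$ by one finite rank term for each subsystem. The norm $\tn\cdot$ is weaker than the Sobolev norm: on a channel that opens at $\lambda$ it sees only the relative motion of the fragments. It is essential that the error in \eqref{eq:intro-mourre} is \emph{quadratic} in $H-\lambda$. If the system becomes part of a larger one and acquires a small external kinetic energy $t$, the commutator gains a multiple of $t$, while the error is only $O(t^2)$. This is why \eqref{eq:intro-mourre} can be proved by induction over the subsystems, regardless of how the lower thresholds accumulate.

Several ingredients are borrowed. The pattern of the induction is that of Froese and Herbst \cite{FH1}, and the weighted virial identity of Section \ref{sec:eigen} comes from \cite{FH2}. The passage from a weakly positive commutator to resolvent bounds follows \cite{Mo,JMP}, in the singular form developed in \cite{BM,FS,Ri}. Replacing $H$ by $H+P$ is a device from \cite{AHS}. Finite rank corrections of a conjugate operator are used, for a different purpose, in \cite{BFSS}. Splitting a state into channel components is familiar from the Faddeev equations and from \cite{SW}.

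Let us fix some notation. Inner products are linear in the second entry. The Sobolev spaces are denoted by $\cH^j$ and their norms by $\|\cdot\|_j$. We write $L^2_\infty=\bigcap_s\jb x^{-s}L^2$, and likewise $\cH^j_\infty$. The generator of dilations is $A=(x\cdot p+p\cdot x)/2=A^a+A_a$. An operator on $L^2(X^a)$ is identified with its tensor product with the identity on any larger space. We fix a radial $\chi\in C_0^\infty$, $0\le\chi\le1$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$, and put $\chi_R(x)=\chi(x/R)$. The letter $C$ denotes positive constants that may change from line to line.

The operator $G$ and the norm are introduced in Section \ref{sec:setup}. In Section \ref{sec:infinity} we prove \eqref{eq:intro-mourre} up to an error that decays at infinity. In Section \ref{sec:eigen} we prove Theorem \ref{thm:eigen} and use it to remove the error. Sections \ref{sec:lap} and \ref{sec:iterated} contain the resolvent bounds, and Section \ref{sec:main} completes the proofs. Some commutator computations are deferred to Appendix \ref{app:algebra}.

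\section{A conjugate operator and a norm for the threshold}\label{sec:setup}

\subsection{Definitions and scheme of the induction}
Put
\[
V_\beta^{(k)}=(-y\cdot\nabla-\tau)^kV_\beta,\qquad\omega_\beta=\jb{y_\beta}^{-\nu/2},
\]
with the following parameters. Under (A) let $\nu=\mu$, and take $\tau\in(0,2)$ so close to $2$ that $V^{(1)}_\beta\ge C^{-1}\omega_\beta^2$ for large $|y_\beta|$. Under (C) let $\mu=\tau=1$ and $\nu=2$, so that $V_\beta^{(k)}=0$ for $k\ge1$. In both cases
\begin{equation}\label{eq:parameters}
\nu\le\min(2,1+\mu),\qquad |V_\beta^{(k)}|\le C_k\omega_\beta^2\quad(k\ge1).
\end{equation}

Let $P^a=1_{\{\lambda\}}(H^a)$ and
\[
\cD^a=\{\varphi\mid (A^a)^k\varphi\in\cH^2_\infty(X^a)\text{ for all }k\ge0\}.
\]
By an \emph{$a$-kernel} we mean a finite sum of operators $|\varphi\rangle\langle\varphi'|$ with $\varphi,\varphi'\in\cD^a$. It preserves $\cD^c$ for every $c\ge a$.

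Suppose that $P^a$ is an $a$-kernel for all $a\le c$. We can then define symmetric $a$-kernels $K^a$ and operators $G^a$, $a\le c$, recursively by
\begin{equation}\label{eq:G}
G^a=A^a+\sum_{b\le a}K^b=(1-P^a)\Big(A^a+\sum_{b<a}K^b\Big)(1-P^a).
\end{equation}
The commutators that we need are
\begin{equation}\label{eq:Bk}
B^a_0=H^a-\lambda,\qquad B^a_{k+1}=i[B^a_k,G^a]-\tau B_k^a .
\end{equation}
They are symmetric on $\cD^a$ and extend to bounded forms on $\cH^1(X^a)$, see Lemma \ref{lem:algebra}. Since both $B_0^a$ and $G^a$ annihilate $\Ran P^a$,
\begin{equation}\label{eq:kill}
B_k^aP^a=0\qquad(k\ge0).
\end{equation}

For $a<c$ and $w\in\cH^1(X^c)$ put
\[
[w]_a^2=\|p_aw\|^2+\sum_{\beta\le c,\ \beta\not\le a}\|\omega_\beta w\|^2,
\]
where $p_a$ now denotes the momentum along $X^c\cap X_a$. The norm is
\begin{equation}\label{eq:norm}
\tn w_c^2=\inf\Big\{\|w_*\|_1^2+\sum_{a<c}[w_a]_a^2\Big\}.
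\end{equation}
The infimum is taken over all splittings
\begin{equation}\label{eq:splitting}
w=w_*+\sum_{a<c}w_a,\qquad w_*,w_a\in\cH^1(X^c),\quad w_a=P^aw_a .
\end{equation}
Being a quotient of a pre-Hilbert norm, $\tn\cdot_c$ comes from an inner product.

\begin{thm}[Mourre estimate at the threshold]\label{thm:mourre}
For every cluster decomposition $c$ the projection $P^c$ is a $c$-kernel, and for all $w\in\cH^1(X^c)$
\begin{equation}\label{eq:mourre}
\jb{w,B_1^cw}\ge C^{-1}\tn{(1-P^c)w}_c^2-C\|(H^c-\lambda)w\|_{-1}^2 .
\end{equation}
\end{thm}

For $c=a_{\min}$ this is trivial. If $\lambda=0$ all terms vanish, and otherwise the last term dominates.

From here to the end of Section \ref{sec:eigen} we fix $c\ne a_{\min}$ and assume the theorem for all $a<c$. We drop the index $c$. Thus $X$, $H$ and $X_a$ stand for $X^c$, $H^c$ and $X^c\cap X_a$, and all pairs and decompositions are understood to be $\le c$. Since $P$ is not yet known to be a kernel, we let
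\[
G=A+\sum_{a<c}K^a+K^c
\]
with an \emph{arbitrary} symmetric $c$-kernel $K^c$, and define $B_k$ by \eqref{eq:Bk}. We shall first take $K^c=0$, and at the very end the kernel given by \eqref{eq:G}.

\subsection{Commutators}
A \emph{weight} is a product of real powers of the functions $\jb{y_\beta}$, $\jb x$ and $\jb{\kappa x}$, where $0<\kappa\le1$. Constants may depend on the exponents but not on $\kappa$. We single out the bounded weights
\[
\Theta_t=\jb x^t\jb{\kappa x}^{-t},\qquad t\ge0 .
\]
For a weight $\vartheta\le1$ we have the elliptic estimate
\begin{equation}\label{eq:elliptic}
\|\vartheta w\|_1\le C\big(\|\vartheta w\|+\|(H-\lambda)w\|_{-1}\big).
\end{equation}
A \emph{symbol} is a real function $j$ on $X$ with $|\partial^\alpha j|\le C_\alpha\jb x^{-|\alpha|}$ for all $\alpha$.

\begin{lemma}\label{lem:algebra}
Let $k\ge0$ and $w,w'\in\cH^1$.
\begin{enumerate}[\normalfont(i)]
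\item Let $F$ be a $b$-kernel, $\vartheta$ a weight and $t\in\R$. Then $\jb{x^b}^t\vartheta F\vartheta^{-1}$ is bounded on $\cH^{-1}$, $L^2$ and $\cH^1$, and $\jb{x^b}^t\vartheta p^bF\vartheta^{-1}$ is bounded on $L^2$. The operator $\vartheta B_k\vartheta^{-1}$ is bounded from $\cH^1$ to $\cH^{-1}$.
\item For $a<c$ and $k\ge1$,
\[
B_k=B_k^a+(2-\tau)^kp_a^2+\sum_{\beta\not\le a}V_\beta^{(k)}+S_{k,a},
\]
where
\[
|\jb{w',S_{k,a}w}|\le C\sum_{\beta\not\le a}\|\jb{y_\beta}^{-\frac{1+\mu}2}w'\|_1\|\jb{y_\beta}^{-\frac{1+\mu}2}w\|_1 .
\]
\item If $j$ is a symbol, then $|\jb{w,[[B_1,j],j]w}|\le C\|\jb x^{-1}w\|_1^2$.
\item If $B$ is a kernel or one of the $B_k$, then
\[
|\jb{w',(\Theta_tB\Theta_t^{-1}-B)w}|\le C\big(\|\jb x^{-1}Aw'\|+\|\jb x^{-1}w'\|_1\big)\|\jb x^{-1}w\|_1 .
\]
\end{enumerate}
\end{lemma}

The proof is given in Appendix \ref{app:algebra}.

\subsection{Properties of the norm}
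If $w_a=P^aw_a$, then Lemma \ref{lem:algebra} (i) gives, for every weight $\vartheta$ and every $t$,
\begin{equation}\label{eq:channel-weights}
\|\jb{x^a}^t\vartheta w_a\|_1\le C\big(\|\vartheta w_a\|+\|\vartheta p_aw_a\|\big).
\end{equation}
In particular,
\begin{equation}\label{eq:channel-weights2}
\|\jb{x^a}^t\omega_\beta w_a\|_1+\|\jb{x^a}^t\jb x^{-\nu/2}w_a\|_1\le C[w_a]_a\qquad(\beta\not\le a).
\end{equation}

\begin{lemma}\label{lem:norm}
For $w,w'\in\cH^1$:
\begin{enumerate}[\normalfont(i)]
\item $\|\jb x^{-\nu/2}w\|_1+\|\jb x^{-1}Aw\|+\|\jb x^{-1}Gw\|\le C\tn w\le C\|w\|_1$.
\item $\tn{jw}\le C\tn w$ for every symbol $j$.
\item $|\jb{w',B_kw}|\le C\tn{w'}\,\tn w$ for every $k\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to consider the terms of a splitting \eqref{eq:splitting} one at a time.

Part (i) follows from \eqref{eq:channel-weights2}, since $A=A^a+A_a$ and $G-A$ is a sum of kernels.

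For (ii) write $jw_a=j(x_a)w_a+(j(x)-j(x_a))w_a$. The first term lies in $\Ran P^a$, and its $[\,\cdot\,]_a$-norm is at most $C[w_a]_a$. The function $j(x)-j(x_a)$ and its gradient are $O(\jb{x^a}^2\jb x^{-1})$. Hence the second term has $\cH^1$-norm at most $C[w_a]_a$.

We turn to (iii). The pairing of $w_*'$ with $w_*$ is covered by Lemma \ref{lem:algebra} (i). By Lemma \ref{lem:algebra} (ii), \eqref{eq:kill} and \eqref{eq:parameters}, for any $v\in\cH^1$,
\[
|\jb{v,B_kw_a}|\le C\Big(\|p_av\|+\sum_{\beta\not\le a}\|\omega_\beta v\|_1\Big)[w_a]_a .
\]
This settles the cases $v=w'_*$ and $v=w_b'$ with $b\le a$, and by symmetry the cases with the roles reversed.

It remains to consider $a$ and $b$ that are not comparable. Choose $\beta\le a$ with $\beta\not\le b$, and $\beta'\le b$ with $\beta'\not\le a$. Let $\vartheta=\omega_{\beta'}/\omega_\beta$. Lemma \ref{lem:algebra} (i) and \eqref{eq:channel-weights2} give
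\begin{equation}\label{eq:incomparable}
|\jb{w_b',B_kw_a}|\le C\|\vartheta^{-1}w_b'\|_1\|\vartheta w_a\|_1\le C[w_b']_b[w_a]_a .
\end{equation}
We note for later use that \eqref{eq:incomparable} also holds for $k=0$.
\end{proof}

For $f\in\cH^{-1}$ let $\tn f_*=\sup\{|\jb{w,f}|\mid\tn w\le1\}\in[0,\infty]$. By Lemma \ref{lem:norm} (i),
\begin{equation}\label{eq:dual}
\|f\|_{-1}\le\tn f_*\le C\|\jb x^{\nu/2}f\|_{-1},\qquad\tn{x\cdot\nabla f}_*\le C\|\jb xf\| .
\end{equation}

The terms of a splitting cannot cancel each other to any great extent.

\begin{lemma}\label{lem:orthogonal}
Let $a\le c$ and $v=v_*+\sum_bv_b$, where $b$ runs over the decompositions with $b\le a$ and $b\ne c$, all terms lie in $L^2$, and $v_b=P^bv_b$. Let $\Lambda$ be either a weight $\le1$ or a function of $p_a$ with values in $[0,1]$. Then
\[
\sum_b\|\Lambda v_b\|\le C\Big(\|\Lambda v\|+\|v_*\|+\sum_b\sum_{\beta\le a,\ \beta\not\le b}\|\omega_\beta v_b\|\Big).
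\]
\end{lemma}

\begin{proof}
Let $b\ne b'$. After exchanging them if necessary, we find $\beta\le b'$ with $\beta\not\le b$. Since $\Lambda$ commutes with $\omega_\beta$, Lemma \ref{lem:algebra} (i) gives
\[
|\jb{\Lambda v_b,\Lambda v_{b'}}|\le\|\omega_\beta v_b\|\,\|\omega_\beta^{-1}\Lambda v_{b'}\|\le C\|\omega_\beta v_b\|\,\|\Lambda v_{b'}\| .
\]
Expand $\|\Lambda(v-v_*)\|^2$ and use this bound on the mixed terms.
\end{proof}

\section{Mourre estimate at infinity}\label{sec:infinity}

\subsection{A single cluster decomposition}
We use one fact from ordinary Mourre theory, see \cite{FH1} and \cite[Section 6.4]{DG}. For every $a$, every $\eta>0$ and \emph{every} real $\lambda'$, thresholds and eigenvalues included, there is an open interval $J\ni\lambda'$ with
\[
1_J(H^a)\,i[H^a,A^a]\,1_J(H^a)\ge-\eta .
\]
The commutator is a bounded form on $\cH^1$, and $\|(1-1_J(H^a))\varphi\|_1\le C\|(H^a-\lambda')\varphi\|_{-1}$. A covering argument therefore gives, for every $\eta>0$ and uniformly for $\lambda'$ in bounded sets,
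\begin{equation}\label{eq:weak}
\jb{\varphi,i[H^a,A^a]\varphi}\ge-\eta\|\varphi\|^2-C_\eta\|(H^a-\lambda')\varphi\|_{-1}^2 .
\end{equation}

\begin{lemma}\label{lem:channel}
Let $a<c$. If $C_a$ is large enough, the form
\[
Q_a[v]=\jb{v,(B_1^a+(2-\tau)p_a^2)v}+C_a\|(H^a+p_a^2-\lambda)v\|_{-1}^2
\]
is non-negative on $\cH^1(X)$, and
\begin{equation}\label{eq:channel}
\tn v^2\le C\Big(Q_a[v]+\sum_{\beta\not\le a}\|\omega_\beta v\|^2\Big).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the fibres.} After a Fourier transformation in $x_a$, the operator $p_a^2$ becomes a number $t\ge0$. For $\varphi\in\cH^1(X^a)$ put
\begin{align*}
n_t&=\|((p^a)^2+t+1)^{1/2}\varphi\|,\\
e_t&=\|((p^a)^2+t+1)^{-1/2}(H^a+t-\lambda)\varphi\| .
\end{align*}
The fibre of $Q_a$ is $Q_{a,t}[\varphi]=\jb{\varphi,B_1^a\varphi}+(2-\tau)t\|\varphi\|^2+C_ae_t^2$.

For $t\le1$ we have $\|(H^a-\lambda)\varphi\|_{-1}^2\le4e_t^2+2t^2\|\varphi\|^2$. Hence the induction hypothesis \eqref{eq:mourre} gives $t_0\in(0,1)$ such that for large $C_a$
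\[
Q_{a,t}[\varphi]\ge C^{-1}\big(\tn{(1-P^a)\varphi}_a^2+t\|\varphi\|^2\big),\qquad t\le t_0 .
\]

We claim that $Q_{a,t}[\varphi]\ge C^{-1}n_t^2$ for $t\ge t_0$, if $C_a$ is large. For $t$ above some $t_1$ we have $n_t\le Ce_t$, and the claim is clear. For $t_0\le t\le t_1$ we write
\[
B_1^a+(2-\tau)t=i[H^a,A^a]+2t+i[H^a+t-\lambda,G^a-A^a]-\tau(H^a+t-\lambda).
\]
Since $G^a-A^a$ is bounded on $\cH^1$, the last two terms have expectation $O(n_te_t)$. Moreover $n_t\le C(\|\varphi\|+e_t)$. The claim now follows from \eqref{eq:weak} with $\lambda'=\lambda-t$ and $\eta=t_0$.

Let $v'=1_{[0,t_0]}(p_a^2)v$. Integrating over the fibres we obtain
\begin{equation}\label{eq:fibres}
\|v-v'\|_1^2+\|p_av'\|^2+M^2\le CQ_a[v],\quad M^2:=\int_{X_a}\tn{(1-P^a)v'}_a^2\,dx_a .
\end{equation}

\emph{Step 2: a splitting of $v'$.} By \eqref{eq:fibres} it remains to prove
\begin{equation}\label{eq:step2}
\tn{v'}\le C\Big(M+\|p_av'\|+\sum_{\beta\not\le a}\|\omega_\beta v'\|\Big).
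\end{equation}
Both sides are continuous on $\cH^1$. We may therefore assume that $v'$ is a finite sum $\sum\varphi_i\otimes\psi_i$, with orthonormal $\psi_i\in\Ran1_{[0,t_0]}(p_a^2)$. Then $M^2=\sum\tn{(1-P^a)\varphi_i}_a^2$. A nearly optimal splitting of each $(1-P^a)\varphi_i$ gives
\[
v'=v_*+\sum_{b\le a}v_b,\qquad v_a=P^av',\quad v_b=P^bv_b .
\]
All terms lie in $\Ran1_{[0,t_0]}(p_a^2)$, and
\[
\|v_*\|_1^2+\sum_{b<a}\Big(\|(p_b-p_a)v_b\|^2+\sum_{\beta\le a,\ \beta\not\le b}\|\omega_\beta v_b\|^2\Big)\le CM^2 .
\]
The parts of $[v_b]_b$ that are still missing are $\|p_av_b\|$ and $\|\omega_\beta v_b\|$ with $\beta\not\le a$. Lemma \ref{lem:orthogonal} bounds them by the right side of \eqref{eq:step2}, if we take $\Lambda=\min(|p_a|,1)$ and $\Lambda=\omega_\beta$.
\end{proof}

\subsection{Patching}

\begin{prop}\label{prop:infinity}
For all $w\in\cH^1$,
\begin{equation}\label{eq:infinity}
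\jb{w,B_1w}\ge C^{-1}\tn w^2-C\|(H-\lambda)w\|_{-1}^2-C\|\jb x^{-1}w\|^2 .
\end{equation}
\end{prop}

\begin{proof}
The open cones $\{y_\beta\ne0\text{ for all }\beta\not\le a\}$, $a<c$, cover $X\setminus\{0\}$. Hence there are symbols $j_a$, $a<c$, with $\sum j_a^2=1$ and
\[
\jb{y_\beta}\ge C^{-1}\jb x\quad\text{on }\supp j_a\text{ for }\beta\not\le a .
\]
Let $\sigma=\min(1,\mu)$ and $e=\|(H-\lambda)w\|_{-1}+\|\jb x^{-\sigma}w\|$. By \eqref{eq:elliptic}, $\|\jb x^{-\sigma}w\|_1\le Ce$. It follows that
\[
\|(H^a+p_a^2-\lambda)j_aw\|_{-1}\le Ce .
\]
For $\beta\not\le a$ we have $V_\beta^{(1)}\ge C^{-1}\omega_\beta^2-C\jb x^{-2\sigma}$ on $\supp j_a$. Under (A) this comes from the choice of $\tau$, and under (C) it is trivial because $\nu=2\sigma$. The localization formula $B_1=\sum_a(j_aB_1j_a+\frac12[[B_1,j_a],j_a])$ and Lemma \ref{lem:algebra} (ii), (iii) now give
\[
\jb{w,B_1w}\ge\sum_a\Big(Q_a[j_aw]+C^{-1}\sum_{\beta\not\le a}\|\omega_\beta j_aw\|^2\Big)-Ce^2 .
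\]
By Lemma \ref{lem:channel} the sum is at least $C^{-1}\sum_a\tn{j_aw}^2$. By Lemma \ref{lem:norm} (ii) this is at least $C^{-1}\tn w^2$.

If $\sigma=1$ we are done. Otherwise (A) holds and $\sigma>\nu/2$. Then $\|\jb x^{-\sigma}w\|\le\eta\tn w+C_\eta\|\jb x^{-1}w\|$ for every $\eta>0$, and we choose $\eta$ small.
\end{proof}

\subsection{The gain from long-range forces}
Under (C) the last term of \eqref{eq:infinity} has the same size as $\tn w^2$, so it is not a compact error. The next lemma repairs this. It is the only place where the condition on the charges is used. The forces between the fragments may have either sign, and they may balance in some configurations.

\begin{lemma}\label{lem:gain}
There is $\delta\in(0,1)$ such that for all $w\in\cH^1$ and $|\zeta|\le1$
\begin{equation}\label{eq:gain1}
\|\jb x^{\delta-1}w\|_1\le C\big(\tn w+|\zeta|^{1/2}\|w\|+\tn{(H-\lambda-\zeta)w}_*\big).
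\end{equation}
Moreover, for every $\eta>0$ there are $R_\eta$ and $C_\eta$ such that
\begin{equation}\label{eq:gain2}
\|1_{\{|x|>R_\eta\}}\jb x^{-1}w\|\le\eta\tn w+C_\eta\|(H-\lambda)w\|_{-1}.
\end{equation}
\end{lemma}

\begin{proof}
Under (A) both bounds follow from Lemma \ref{lem:norm} (i), with $\delta=1-\mu/2$. Assume (C). Choose a splitting of $w$ that realizes $\tn w$ up to a factor $2$. The term $w_*$ is harmless, so we fix $a<c$ with $P^a\ne0$ and estimate $w_a$. We put $r=|x_a|$ and regard $w_a$ as a function on $X_a$ with values in the finite dimensional space $\Ran P^a$.

\emph{Step 1: the effective potential.} The restriction of $I_a$ to $X_a$ is
\[
U(x_a)=\sum_l\frac{Z_l}{|z_l|} .
\]
Here $l$ runs over the pairs of clusters of $a$ that lie in a common cluster of $c$, the vector $z_l$ is their relative position, and $Z_l$ is the product of their charges. The sum is not empty, and $Z_l\ne0$ by (C). We claim that for all $\phi=P^a\phi\in\cH^1$
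\begin{equation}\label{eq:effective}
|\jb{\phi,(H-\lambda)w}-\jb{\phi,Uw_a}|\le C[\phi]_a\tn w .
\end{equation}

We have $(H-\lambda)\phi=(p_a^2+I_a)\phi$. For $\beta\not\le a$ the map $y_\beta$ sends $X_a$ onto $\R^3$. Hardy's inequality in the variable $x_a$ thus gives
\[
\|\jb{x^a}|y_\beta|^{-1}\phi\|\le C\|\jb{x^a}p_a\phi\|\le C[\phi]_a .
\]
This bounds the contribution of $w_*$ to \eqref{eq:effective}. It also bounds that of $w_b$ for $b<a$, because $\|p_aw_b\|+\|\jb{x^a}^{-1}w_b\|\le C[w_b]_b$. For $b>a$ we exchange the roles of $\phi$ and $w_b$. If $a$ and $b$ are not comparable we use \eqref{eq:incomparable}. Finally,
\[
\Big|\frac1{|y_\beta(x)|}-\frac1{|y_\beta(x_a)|}\Big|\le\frac{C|x^a|}{|y_\beta(x)|\,|y_\beta(x_a)|},
\]
so two applications of Hardy's inequality give $|\jb{\phi,(I_a-U)w_a}|\le C[\phi]_a[w_a]_a$. This proves \eqref{eq:effective}.

\emph{Step 2: the set where $U$ is small.} Let
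\[
\Pi=\prod_l\frac{|z_l|}r,\qquad\Phi=r\Pi U=\sum_lZ_l\prod_{l'\ne l}\frac{|z_{l'}|}r .
\]
Both functions are homogeneous of degree zero and Lipschitz on the unit sphere. Multiply together the functions $\sum_l\pm Z_l\prod_{l'\ne l}|z_{l'}|$ for all choices of signs. The product is even in each $|z_l|$, so it is a homogeneous polynomial on $X_a$. No factor vanishes at a point where exactly one $z_l$ is zero, so the polynomial is not zero. On the shell $\{1\le r\le2\}$ it is bounded by $C|\Phi|$. The standard sublevel set estimate for polynomials therefore shows that the part of this shell where $|\Phi|\le t$ has measure at most a constant times a positive power of $t$.

Let $\Omega_R=\{R\le r\le2R\}$ and
\[
e_R=\int_{\Omega_R}\big(|p_aw_a|^2+r^{-2}|w_a|^2\big)dx_a .
\]
By Hardy's inequality the sum of the $e_R$ over dyadic $R$ is at most $C\tn w^2$. On $\{|\Phi|\le t\}$ we apply the inequalities of H\"older and Sobolev, after scaling $\Omega_R$ to $\Omega_1$. For some $\alpha\in(0,1)$ and all $t\in(0,1]$ this gives
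\begin{equation}\label{eq:shell}
\int_{\Omega_R}r^{-2}|w_a|^2\le Ct^\alpha e_R+t^{-2}\int_{\Omega_R}r^{-2}\Phi^2|w_a|^2 .
\end{equation}

\emph{Step 3: conclusion.} We use \eqref{eq:effective} with $\phi=h\,\Pi\Phi\,w_a$ and $h=h(r)\ge0$, so that $\jb{\phi,Uw_a}=\int hr^{-1}\Phi^2|w_a|^2$.

First take $h=1-\chi(x_a)$. Then $\tn\phi\le[\phi]_a\le C\tn w$. Lemma \ref{lem:orthogonal} with $\Lambda=1$ gives $\|\phi\|\le C(\|w\|+\tn w)$. Hence $\int_{r\ge2}r^{-1}\Phi^2|w_a|^2$ is bounded by the square of the right side of \eqref{eq:gain1}. Put $t=R^{-1/4}$ in \eqref{eq:shell}, multiply by $R^{\alpha/4}$ and sum over dyadic $R\ge2$. In view of \eqref{eq:channel-weights} this gives \eqref{eq:gain1} for $w_a$, with $\delta=\alpha/8$.

Next take $h=r^{-1}(1-\chi_R(x_a))$ with $R\ge1$. Now $\|\phi\|_1\le C\tn w$ and $[\phi]_a\le CR^{-1}\tn w$. We sum \eqref{eq:shell} with a fixed $t$ and obtain
\[
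\int_{r\ge2R}r^{-2}|w_a|^2\le C(t^\alpha+t^{-2}R^{-1})\tn w^2+Ct^{-2}\tn w\,\|(H-\lambda)w\|_{-1}.
\]
The region $\{r\le2R,\ |x|>R_\eta\}$ contributes at most $C(R/R_\eta)^2\tn w^2$ to $\|\jb x^{-1}w_a\|^2$. Choosing in turn $t$ small, $R$ large and $R_\eta$ large, we get \eqref{eq:gain2}.
\end{proof}

\section{Eigenvalue at the threshold}\label{sec:eigen}

We shall use the identity
\begin{equation}\label{eq:virial}
\jb{w,B_1w}=2\Re\jb{(H-\lambda)w,(iG-\tfrac\tau2)w},\qquad w\in\cH^2_\infty .
\end{equation}

\begin{prop}\label{prop:rellich}
Let $0<\gamma<\delta/2$. There are $C$ and $R_0$ such that every $u\in H^1_{\rm loc}$ satisfying \eqref{eq:class} obeys
\begin{equation}\label{eq:rellich}
\|\jb x^{\delta-1}e^{\jb x^\gamma}u\|\le C\|1_{\{|x|\le R_0\}}u\| .
\end{equation}
The projection $P$ is a $c$-kernel.
\end{prop}

\begin{proof}
We take $K^c=0$. By elliptic regularity $u\in H^2_{\rm loc}$. Let $\Theta=\Theta_\gamma$, so that $1\le\Theta\le\jb x^\gamma$ and $\Theta$ is bounded for fixed $\kappa$. We have $\nabla\Theta=gx$, where $g=\gamma(1-\kappa^2)\Theta\jb x^{-2}\jb{\kappa x}^{-2}$ satisfies
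\[
0\le g\le\Theta\jb x^{-2},\qquad|x\cdot\nabla g|\le Cg .
\]
Put
\[
\xi=\chi_Re^\Theta,\qquad w=\xi u,\qquad M=\|\jb x^{-1}\Theta^2e^\Theta u\|<\infty .
\]
Below, $o(1)$ refers to the limit $R\to\infty$ with $\kappa$ fixed. The equation for $u$ gives
\begin{equation}\label{eq:Hw}
(H-\lambda)w=-2g\xi\,x\cdot\nabla u-g_1\xi u+f_R,\qquad|g_1|\le Cg\Theta .
\end{equation}
Here $g_1=e^{-\Theta}\Delta e^\Theta$, and $f_R$ collects the terms in which $\chi_R$ is differentiated. By \eqref{eq:class}, $\|\jb xf_R\|=o(1)$. Since $iG-x\cdot\nabla$ is a constant plus a sum of kernels, and $|x\cdot\nabla\xi|\le C\Theta e^\Theta$, we also have
\begin{equation}\label{eq:Gw}
(iG-\tfrac\tau2)w=\xi\,x\cdot\nabla u+w',\qquad\|\jb x^{-1}\Theta w'\|\le CM+o(1).
\end{equation}
Insert \eqref{eq:Hw} and \eqref{eq:Gw} in \eqref{eq:virial}. With $D=\|g^{1/2}\xi\,x\cdot\nabla u\|$ we obtain
\[
\jb{w,B_1w}\le-4D^2+CDM+CM^2+o(1)\le CM^2+o(1).
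\]

Next write $g\xi\,x\cdot\nabla u=x\cdot\nabla(g\xi u)-(x\cdot\nabla(g\xi))u$ in \eqref{eq:Hw}. By \eqref{eq:dual},
\[
\|(H-\lambda)w\|_{-1}\le\tn{(H-\lambda)w}_*\le CM+o(1).
\]
Proposition \ref{prop:infinity} now gives $\tn w\le CM+o(1)$. We apply \eqref{eq:gain1} with $\zeta=0$ and let $R\to\infty$. The result is
\[
\|\jb x^{\delta-1}e^\Theta u\|\le C\|\jb x^{-1}\Theta^2e^\Theta u\|<\infty ,
\]
with $C$ independent of $\kappa$. Since $\Theta^2\le\jb x^{2\gamma}$ and $2\gamma<\delta$, the part of the right side where $|x|>R_0$ is absorbed by the left side if $R_0$ is large. Letting $\kappa\to0$ proves \eqref{eq:rellich}.

Eigenfunctions lie in $\cH^2$ and so satisfy \eqref{eq:class}. By \eqref{eq:rellich} the unit ball of $\Ran P$ is compact. Hence $P$ has finite rank, and $\Ran P\subset\cH^2_\infty$. All iterated commutators of $H$ with $A$ map $\cH^2_\infty$ to $L^2_\infty$. Thus, if $u\in\Ran P$ and $A^lu\in\cH^2_\infty$ for $l<k$, then $A^ku\in\cH^1_\infty$ and $(H-\lambda)A^ku\in L^2_\infty$. It follows that $A^ku\in\cH_\infty^2$. So $\Ran P\subset\cD^c$.
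\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mourre}]
We can now take for $K^c$ the kernel given by \eqref{eq:G}. By \eqref{eq:kill} it suffices to prove \eqref{eq:mourre} when $Pw=0$. If it fails, there are $w_n\in\cH^1$ with
\[
Pw_n=0,\qquad\tn{w_n}=1,\qquad\jb{w_n,B_1w_n}+n\|(H-\lambda)w_n\|_{-1}^2\le1/n .
\]
By Lemma \ref{lem:norm} (iii), $(H-\lambda)w_n\to0$ in $\cH^{-1}$. By Lemma \ref{lem:norm} (i), a subsequence converges in $L^2_{\rm loc}$ to a function $u\in H^1_{\rm loc}$ that satisfies \eqref{eq:class}. By \eqref{eq:gain2}, even $\jb x^{-1}w_n\to\jb x^{-1}u$ in $L^2$. Proposition \ref{prop:rellich} shows that $u$ is square integrable, so
\[
u=Pu=\lim Pw_n=0 .
\]
Thus both error terms in \eqref{eq:infinity} tend to zero along the subsequence. This contradicts $\limsup\jb{w_n,B_1w_n}\le0$, and the induction is complete.
\end{proof}

\section{Limiting absorption principle for $H+P$}\label{sec:lap}

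From now on $c=a_{\max}$ and $\cD=\cD^{a_{\max}}$. Put
\[
\hat H=H-\lambda+P,\qquad\hat R(\zeta)=(\hat H-\zeta)^{-1},\qquad\hat B_k=B_k+(-\tau)^kP .
\]
Then $\hat B_0=\hat H$ and $\hat B_{k+1}=i[\hat B_k,G]-\tau\hat B_k$. The bounds of Lemma \ref{lem:algebra} (i), (iv) and Lemma \ref{lem:norm} (iii) hold for $\hat B_k$. Since $Pw=P\hat Hw$, Theorem \ref{thm:mourre} takes the form
\begin{equation}\label{eq:mourre-hat}
\jb{w,\hat B_1w}\ge C^{-1}\tn w^2-C\|\hat Hw\|_{-1}^2 .
\end{equation}

Fix $\theta\in(0,\pi)$. For an integer $n\ge1$ and $\epsilon>0$ define
\[
L_\epsilon=\sum_{k=0}^n\frac{(-i\epsilon)^k}{k!}\hat B_k-e^{i\tau\epsilon}\zeta\;:\;\cH^1\to\cH^{-1}.
\]
The adjoint $L_\epsilon^*$ arises by reversing the signs of $\epsilon$ and $\Im\zeta$. The next two lemmas hold for it as well, with the same proofs.

\begin{lemma}\label{lem:quadratic}
There are $\rho\in(0,\frac12)$, independent of $n$, and $\epsilon_0=\epsilon_0(n)\in(0,1)$ such that for $\zeta\in\Gamma_{\theta,\rho}$ and $0<\epsilon\le\epsilon_0$ the operator $L_\epsilon$ is invertible, and
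\begin{align}
\tn w^2+|\zeta|\|w\|^2&\le C\epsilon^{-1}|\Im\jb{w,L_\epsilon w}|+C\|L_\epsilon w\|_{-1}^2,\label{eq:quadratic}\\
\tn w+\|\jb x^{\delta-1}w\|_1&\le C\epsilon^{-1}\tn{L_\epsilon w}_* .\label{eq:linear}
\end{align}
The constants do not depend on $\zeta$ and $\epsilon$.
\end{lemma}

\begin{proof}
For small $\epsilon$ we have $\Im(e^{i\tau\epsilon}\zeta)\ge C^{-1}\epsilon|\zeta|$. By \eqref{eq:mourre-hat} and Lemma \ref{lem:norm} (iii),
\begin{gather*}
-\epsilon^{-1}\Im\jb{w,L_\epsilon w}\ge(C^{-1}-C_n\epsilon)\tn w^2+C^{-1}|\zeta|\|w\|^2-C\|\hat Hw\|_{-1}^2,\\
\|\hat Hw\|_{-1}\le\|L_\epsilon w\|_{-1}+C_n\epsilon\tn w+|\zeta|\|w\| ,
\end{gather*}
where only $C_n$ depends on $n$. For small $\rho$ and $\epsilon_0$ these two bounds give \eqref{eq:quadratic}. Together with \eqref{eq:elliptic} they show that $L_\epsilon$ is bounded below as a map from $\cH^1$ to $\cH^{-1}$. The same is true of $L_\epsilon^*$, so $L_\epsilon$ is invertible.

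From \eqref{eq:quadratic} we get $\tn w+|\zeta|^{1/2}\|w\|\le C\epsilon^{-1}\tn{L_\epsilon w}_*$. Furthermore,
\[
\tn{(H-\lambda-e^{i\tau\epsilon}\zeta)w}_*\le\tn{L_\epsilon w}_*+C\tn w .
\]
Now \eqref{eq:linear} follows from \eqref{eq:gain1}.
\end{proof}

Let $T_\epsilon=e^{i\tau\epsilon}L_\epsilon^{-1}$. For fixed $\zeta$ it converges in norm to $\hat R(\zeta)$ as $\epsilon\to0$.

\begin{lemma}\label{lem:weights}
For every $s\ge0$ there is $M$, independent of $n$, such that uniformly in $\zeta\in\Gamma_{\theta,\rho}$
\[
\|\jb x^sT_\epsilon f\|_1\le C\epsilon^{-M}\|\jb x^{s+2}f\|_{-1}.
\]
\end{lemma}

\begin{proof}
Let $w=L_\epsilon^{-1}f$. Then
\[
L_\epsilon\Theta_tw=\Theta_tf-(\Theta_tL_\epsilon\Theta_t^{-1}-L_\epsilon)\Theta_tw .
\]
Apply \eqref{eq:linear} to $\Theta_tw$, use Lemma \ref{lem:algebra} (iv) and \eqref{eq:dual}, and let $\kappa\to0$. This gives
\[
\|\jb x^{t+\delta-1}w\|_1\le C\epsilon^{-1}\big(\|\jb x^{t+1}f\|_{-1}+\|\jb x^{t-1}w\|_1\big),
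\]
and for $t=0$ the last term is absent. We use this for $t=0,\delta,2\delta,\dots$ until $t+\delta-1\ge s$.
\end{proof}

\begin{lemma}\label{lem:derivative}
There is a factor $c_\epsilon$ of modulus $1/n!$ such that for $f,f'\in L^2_\infty$
\[
\frac d{d\epsilon}\jb{f',T_\epsilon f}=\jb{GT_\epsilon^*f',f}-\jb{f',GT_\epsilon f}+c_\epsilon\epsilon^n\jb{T_\epsilon^*f',\hat B_{n+1}T_\epsilon f}.
\]
\end{lemma}

\begin{proof}
The recursion for $\hat B_k$ gives
\[
\frac d{d\epsilon}L_\epsilon=[L_\epsilon,G]+i\tau L_\epsilon+i\frac{(-i\epsilon)^n}{n!}\hat B_{n+1}.
\]
In the derivative of $T_\epsilon$ the middle term cancels against the derivative of $e^{i\tau\epsilon}$. It remains to expand the commutator. By Lemma \ref{lem:weights} the vectors $w=T_\epsilon f$ and $w'=T_\epsilon^*f'$ lie in $\cH^1_\infty$, and $L_\epsilon w$ and $L_\epsilon^*w'$ lie in $L^2$. For such vectors
\[
\jb{w',[L_\epsilon,G]w}=\jb{L_\epsilon^*w',Gw}-\jb{Gw',L_\epsilon w}.
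\]
To see this, replace $A$ by $(it)^{-1}(e^{itA}-1)$, which is bounded on $\cH^{\pm1}$, and let $t\to0$.
\end{proof}

\begin{prop}\label{prop:lap}
Let $s>\frac12+\frac\mu4$ under {\rm(A)}, and $s\ge1$ under {\rm(C)}. Then $\jb x^{-s}\hat R(\zeta)\jb x^{-s}$ is bounded on $\Gamma_{\theta,\rho}$.
\end{prop}

\begin{proof}
We may assume $s\le1$. Take $n=1$, and let $f\in C_0^\infty$ with $\|\jb x^sf\|=1$. Under (C) put $f_\epsilon=f$ and $\alpha=0$. Under (A) put
\[
f_\epsilon=\chi(\epsilon^{2/(2-\mu)}x)f,\qquad\alpha=\frac{1-s}{1-\mu/2}<\frac12 .
\]
In both cases
\[
\tn{f_\epsilon}_*\le C,\qquad\|\jb xf_\epsilon\|+\|\jb x^{\nu/2}\partial_\epsilon f_\epsilon\|\le C\epsilon^{-\alpha}.
\]
Let $F(\epsilon)=\jb{f_\epsilon,T_\epsilon f_\epsilon}$. By \eqref{eq:quadratic},
\[
D:=\tn{T_\epsilon f_\epsilon}+\tn{T_\epsilon^*f_\epsilon}\le C\epsilon^{-1/2}(1+|F(\epsilon)|)^{1/2}.
\]
Lemmas \ref{lem:derivative} and \ref{lem:norm} give
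\[
|F'(\epsilon)|\le C\epsilon^{-\alpha}D+C\epsilon D^2\le C\epsilon^{-\alpha-1/2}(1+|F(\epsilon)|).
\]
By \eqref{eq:linear}, $|F(\epsilon_0)|\le C$. Since $\epsilon^{-\alpha-1/2}$ is integrable at zero, Gronwall's inequality yields $|\jb{f,\hat R(\zeta)f}|\le C$. Polarization completes the proof.
\end{proof}

\section{Iterated resolvents for $H+P$}\label{sec:iterated}

\begin{prop}\label{prop:iterated}
For every $k\ge1$ there is $s$ such that $\jb x^{-s}\hat R(\zeta)^k\jb x^{-s}$ is bounded on $\Gamma_{\theta,\rho}$.
\end{prop}

\begin{proof}
Put $\|f\|_{(j)}=\sum_{l\le j}\|\jb x^{2k+2}A^lf\|$, so that $\|Gf\|_{(j)}\le C\|f\|_{(j+1)}$. For $f,f'\in\cD$ let $F(\epsilon;f',f)=\jb{f',T_\epsilon^kf}$. The operator $\hat B_{n+1}$ is bounded from $\jb x^{-s}\cH^1$ to $\jb x^{-s}\cH^{-1}$ for all $s$. Hence Lemmas \ref{lem:weights} and \ref{lem:derivative} give an integer $M$, which depends on $k$ but not on $n$, such that
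\begin{gather*}
|F(\epsilon;f',f)|\le C\epsilon^{-M}\|f'\|_{(0)}\|f\|_{(0)},\\
|\partial_\epsilon F(\epsilon;f',f)-F(\epsilon;f',Gf)+F(\epsilon;Gf',f)|\le C\epsilon^{n-M}\|f'\|_{(0)}\|f\|_{(0)}.
\end{gather*}
Choose $n=M$. Each integration from $\epsilon$ to $\epsilon_0$ gains one power of $\epsilon$ and costs one factor $G$. Starting from the bound $\epsilon^{-M-1/2}$ and integrating $M+1$ times, we arrive at
\begin{equation}\label{eq:F-bounded}
|F(\epsilon;f',f)|+|\partial_\epsilon F(\epsilon;f',f)|\le C\|f'\|_{(M+2)}\|f\|_{(M+2)},
\end{equation}
uniformly in $\zeta$ and $\epsilon$. Letting $\epsilon\to0$ gives the same bound for $\jb{f',\hat R(\zeta)^kf}$.

It remains to trade powers of $A$ for powers of $\jb x$. Let $S=\hat R(i)$. The iterated commutators of $\hat H$ with $A$ are bounded from $\jb x^{-s}\cH^2$ to $\jb x^{-s}L^2$. Therefore $S$ preserves $\cD$, and by induction on $J$
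\[
\|S^Jf\|_{(J)}\le C\|\jb x^{2k+2+J}f\| .
\]
By repeated use of $\hat R(\zeta)=S+(\zeta-i)S\hat R(\zeta)$ we write $\hat R(\zeta)^k$ as a linear combination, with bounded coefficients, of powers of $S$ and of operators $S^J\hat R(\zeta)^lS^J$ with $l\le k$. For large $J$ the claim follows.
\end{proof}

\section{Proof of the main results}\label{sec:main}

\subsection{Proof of Theorems \ref{thm:eigen}, \ref{thm:lap} and \ref{thm:iterated}}
Theorem \ref{thm:eigen} is Proposition \ref{prop:rellich} for $c=a_{\max}$, with a slightly smaller $\gamma$.

The bounds in Theorems \ref{thm:lap} and \ref{thm:iterated} follow from Propositions \ref{prop:lap} and \ref{prop:iterated}, because
\[
\hat R(\zeta)^k=R(\lambda+\zeta)^k(1-P)+(1-\zeta)^{-k}P .
\]
The $k$th derivative of $R(\lambda+\zeta)(1-P)=R(\lambda+\zeta)+\zeta^{-1}P$ equals $k!R(\lambda+\zeta)^{k+1}(1-P)$, and $\Gamma_{\theta,\rho}$ is convex. Hence each derivative is Lipschitz continuous in suitable weighted spaces and extends to the closure of $\Gamma_{\theta,\rho}$. Taylor's formula gives the expansion.

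Finally, $\|\jb x^{-s}(\hat R(\zeta)-\hat R(\zeta'))\jb x^{-s}\|$ is $O(1)$ for every $s>s_0$, and it is $O(|\zeta-\zeta'|)$ for large $s$. The three lines theorem gives H\"older continuity for every $s>s_0$. \qed

\subsection{Proof of Theorem \ref{thm:decay}}
For (i), Stone's formula gives
\[
e^{-it(H-\lambda)}(g1_{(\lambda,\infty)})(H)=\int_0^\rho e^{-it\zeta}g(\lambda+\zeta)E'(\lambda+\zeta)\,d\zeta .
\]
By Theorem \ref{thm:iterated} we may integrate by parts twice in weighted spaces. This proves the claim.

For (ii), suppose that $E'(\lambda+0)=0$. We show that the equation $(H-\lambda)u=f$ then always has a solution that carries no flux. After that we exhibit an $f$ for which this is impossible.

\emph{Step 1.} Let $f\in\cD$ and $u=\lim_{\zeta\to0}\hat R(\zeta)f$. Then $(H-\lambda)u=(1-P)f$ and $\|\jb x^{-1}u\|\le C\|\jb xf\|$. By our supposition $\jb{f,u}$ is real. Take $\zeta=\epsilon e^{i\theta/2}$ and $w_\epsilon=L_\epsilon^{-1}f$, with $n$ as in \eqref{eq:F-bounded} for $k=1$. That bound and the Lipschitz continuity of $\hat R$ give
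\[
\jb{f',w_\epsilon}=\jb{f',u}+O(\epsilon)\qquad\text{for every }f'\in\cD .
\]
In particular $\Im\jb{w_\epsilon,L_\epsilon w_\epsilon}=O(\epsilon)$. By \eqref{eq:quadratic}, $\tn{w_\epsilon}$ stays bounded as $\epsilon\to0$. Hence $\jb x^{-1}Au\in L^2$, and therefore
\begin{equation}\label{eq:noflux}
\|\jb x[H,\chi_R]u\|\to0\qquad\text{as }R\to\infty .
\end{equation}

From \eqref{eq:infinity}, \eqref{eq:virial} and Lemma \ref{lem:norm} (i) we have
\[
\tn w\le C\big(\|\jb x(H-\lambda)w\|+\|\jb x^{-1}w\|\big),\qquad w\in\cH^2_\infty .
\]
Taking $w=\chi_Ru$ we get $\|\jb x^{-1}u\|+\|\jb x^{-1}Au\|\le C\|\jb xf\|$. By density, for every $f\in\jb x^{-1}L^2$ there is a solution of $(H-\lambda)u=(1-P)f$ that obeys this bound, and hence \eqref{eq:noflux}.

\emph{Step 2.} Let $a$ be the decomposition that separates one electron from the rest. By the HVZ theorem and Zhislin's theorem \cite[Sections XIII.3 and XIII.5]{RS}, the number $\lambda'=\inf\sigma_{\rm ess}(H)$ is an eigenvalue of $H^a$. A normalized eigenfunction $\varphi$ lies in $\cD^a$, by Theorem \ref{thm:mourre} at the energy $\lambda'$. With $r=|x_a|$ and some $q>0$ we have
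\[
\|\jb{x^a}(I_a+q/r)\varphi\|_{L^2(X^a)}=O(r^{-2})\qquad\text{as }r\to\infty .
\]
Put $k(r)=(\lambda-\lambda'+q/r)^{1/2}$ and
\[
v=\varphi\otimes\psi,\qquad\psi(x_a)=(1-\chi(x_a))\,r^{-1}k(r)^{-1/2}\exp\Big(i\int_1^rk\Big).
\]
Then $\psi=O(r^{-3/4})$ and $(p_a^2-k^2)\psi=O(r^{-11/4})$. As $\dim X_a=3$, both $\jb x^{-1}v$ and $\jb xf$ lie in $L^2$, where $f=(H-\lambda)v$. Since eigenfunctions decay rapidly, $Pf=0$. By Green's formula,
\[
\Im\jb{v,f}=-\lim_{r\to\infty}4\pi r^2\Im(\bar\psi\,\partial_r\psi)=-4\pi .
\]

On the other hand, let $u$ be the solution from Step 1 for this $f$. By \eqref{eq:noflux},
\[
\jb{v,f}=\lim_{R\to\infty}\jb{v,(H-\lambda)\chi_Ru}=\jb{f,u}.
\]
In the same way $\jb{u,f}=\jb{f,u}$. So $\jb{v,f}$ is real, which is a contradiction. \qed

\appendix

\section{Verification of Lemma \ref{lem:algebra}}\label{app:algebra}

Call a \emph{word} a product $F_1\cdots F_i\,L\,F_{i+1}\cdots F_j$ with $j\ge0$. Here the $F$'s are kernels, and the \emph{local factor} $L$ is $1$, $p_b^2$ or $V_\beta^{(l)}$. If $F$ is a $b$-kernel, then so is $[F,A]=[F,A^b]$. Moreover
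\[
i[p_b^2,A]=2p_b^2,\qquad i[V_\beta^{(l)},A]=V_\beta^{(l+1)}+\tau V_\beta^{(l)} .
\]
Hence $B_k$ is a linear combination of words, and the only kinetic factor needed for it is $p^2$. We use repeatedly that a $b$-kernel commutes with functions of $x_b$, and that it stays bounded on $\cH^{-1}$, $L^2$ and $\cH^1$ when multiplied by powers of $\jb{x^b}$ on either side.

{\bf Proof of (i).} By Peetre's inequality, the quotient $\vartheta(x)/\vartheta(x_b)$, its inverse and their gradients are bounded by a power of $\jb{x^b}$. This gives the statements on kernels. A local factor conjugated by a weight is bounded from $\cH^1$ to $\cH^{-1}$. The statement on $B_k$ follows.

{\bf Proof of (ii).} Let ${\mathcal S}_a$ be the linear span of the following two kinds of operators:
\begin{itemize}
\item words that contain a $b$-kernel with $b\not\le a$;
\item products of kernels with one factor $[V_\beta^{(l)},F]$, where $F$ is a kernel and $\beta\not\le a$.
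\end{itemize}
This space is invariant under commutation with $A$ and under multiplication by kernels. The formula in (ii) holds for $k=0$ with $S_{0,a}=0$. We have
\[
G=G^a+A_a+\sum_{b\not\le a}K^b ,
\]
where $A_a$ commutes with $B^a_k$ and $G^a$ commutes with $p_a^2$. By induction the formula holds for all $k$ with $S_{k,a}\in{\mathcal S}_a$.

It remains to estimate the elements of ${\mathcal S}_a$. By (i) we may move weights past all other factors. A $b$-kernel with $b\not\le a$ absorbs every power of $\jb{y_\beta}$ for some $\beta\le b$ with $\beta\not\le a$. This takes care of the first kind.

For the second kind, write $V_\beta^{(l)}$ as a compactly supported function of $y_\beta$ plus a smooth function $W$ with $|\nabla W|\le C\jb{y_\beta}^{-1-\mu}$. The compactly supported part absorbs every power of $\jb{y_\beta}$. If $F$ is a $b$-kernel, then $[W,F]=[W(x)-W(x_b),F]$, and
\[
|W(x)-W(x_b)|\le C\jb{x^b}^{2+\mu}\jb{y_\beta}^{-1-\mu}.
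\]
This gives the required decay.

{\bf Proof of (iii).} In commutators with a $b$-kernel we may replace $j$ by $j(x)-j(x_b)$. This function and its gradient are $O(\jb{x^b}^2\jb x^{-1})$. So a single commutator of a kernel with $j$ gains a factor $\jb x^{-1}$, and a double commutator gains $\jb x^{-2}$. The same is true of the local factors. The Leibniz rule and (i) give the claim.

{\bf Proof of (iv).} Let $\Theta=\Theta_t$. Since $|x|^2=|x_b|^2+|x^b|^2$, the functions $(\Theta(x)/\Theta(x_b))^{\pm1}-1$ and their gradients are bounded by $\jb x^{-2}$ times a power of $\jb{x^b}$. So for a $b$-kernel $F$ the difference $\Theta F\Theta^{-1}-F$ gains a factor $\jb x^{-2}$. Potentials commute with $\Theta$. If we write $\nabla\Theta=g\Theta x$, then $g=O(\jb x^{-2})$ and
\[
\Theta p^2\Theta^{-1}-p^2=2iAg+O(\jb x^{-2}).
\]
In a word we move this $A$ to the far left, which only produces new kernels. The result is
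\[
\Theta B\Theta^{-1}-B=AE_1+E_2 ,
\]
where $\jb xE_1\jb x$ is bounded on $L^2$ and $\jb xE_2\jb x$ is bounded from $\cH^1$ to $\cH^{-1}$. This proves (iv). \qed

\section{Molecules with fixed nuclei}\label{app:molecule}

Let $Z_l>0$ and $\mathbf r_l\in\R^3$ be finitely many nuclear charges and positions. On $L^2(\R^{3N})$ consider
\[
H=\sum_{j=1}^N\big(p_j^2+v(x_j)\big)+\sum_{i<j}\frac1{|x_i-x_j|},\qquad v(y)=-\sum_l\frac{Z_l}{|y-\mathbf r_l|}.
\]

\begin{thm}
If $Z=\sum Z_l>N-1$, then Theorems \ref{thm:eigen}--\ref{thm:decay} hold for this operator at every $\lambda$, with $\lambda\ge\inf\sigma_{\rm ess}(H)$ in Theorem \ref{thm:decay} {\rm(ii)}.
\end{thm}

\begin{proof}
We regard the nuclei together as the particle $0$, of infinite mass and charge $Z$, and follow the proof under (C). Dilations move the singularities of $v$, so we deform them, as in \cite{Hu}. Choose $Y\in C_0^\infty(\R^3;\R^3)$ with $Y(y)=-y$ near every $\mathbf r_l$. Let $J_a$ be the set of electrons in the cluster of $a$ that contains $0$. We replace $A^a$ everywhere by
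\[
\tilde A^a=A^a+\tfrac12\sum_{j\in J_a}\big(Y(x_j)\cdot p_j+p_j\cdot Y(x_j)\big).
\]
Its flow preserves the weighted Sobolev spaces. Three points have to be checked.

\emph{Lemma \ref{lem:algebra}.} Let $i,j\in J_c$, and apply $i[\,\cdot\,,\tilde A^c]-1$ a number $k\ge1$ of times. Then $p_j^2+v(x_j)$ becomes $p_j^2+L_j^{(k)}$. Here $L_j^{(k)}$ is a second order operator in $x_j$ with coefficients in $C_0^\infty$, plus a potential that has Coulomb singularities and is $O(|x_j|^{-2})$ at infinity. The function $|y_{ij}|^{-1}$ becomes a function $L_{ij}^{(k)}$ that is bounded by $C|y_{ij}|^{-1}\jb{y_{ij}}^{-1}$ and vanishes unless $x_i$ or $x_j$ lies in $\supp Y$. The clusters of $c$ that consist of electrons only are dilated as before. In particular, all iterated commutators are still bounded from weighted $\cH^2$ to weighted $L^2$.

We admit $L_j^{(k)}$ and $L_{ij}^{(k)}$ as local factors. Both remain bounded from $\cH^1$ to $\cH^{-1}$ when multiplied by $\jb{x_j}$ on each side. Electrons alone have no bound states. So $P^b=K^b=0$ unless every cluster of $b$ that does not contain $0$ is a single electron, and only kernels with such $b$ occur. For these, $[F,\tilde A^c]=[F,\tilde A^b]$ is again a kernel.

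Parts (i) and (iii) now follow as before. In (ii), the kernels $K^b$ with $b\le a$ act only on electrons in $J_a$. The new terms of $B_k$ that belong neither to $B_k^a$ nor to ${\mathcal S}_a$ are therefore words with a local factor $L_j^{(l)}$ or $L_{ij}^{(l)}$, where $l\ge1$ and $j\notin J_a$. They obey the required bound with $\beta=(0j)$. In (iv), $\nabla_{x_j}\log\Theta_t=O(\jb x^{-2})$ when $x_j$ is bounded, so the new factors contribute only to $E_2$.

\emph{The estimate \eqref{eq:weak}.} We recall the argument of \cite{FH1}, which applies to $\tilde A$. Use induction over the subsystems. If \eqref{eq:weak} fails for $H$ at $\lambda'$, there are unit vectors $w_n$ with $(H-\lambda')w_n\to0$ in $\cH^{-1}$ and $\jb{w_n,i[H,\tilde A]w_n}\le-\eta$. A subsequence converges weakly in $\cH^1$ to some $u\in\ker(H-\lambda')$. By the virial theorem, $v_n=w_n-u$ satisfies $\limsup\jb{v_n,i[H,\tilde A]v_n}\le-\eta$. Also $v_n\to0$ in $H^1_{\rm loc}$. With the partition of unity from Proposition \ref{prop:infinity} we thus have
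\[
\jb{v_n,i[H,\tilde A]v_n}=\sum_a\jb{j_av_n,(i[H^a,\tilde A^a]+2p_a^2)j_av_n}+o(1),
\]
and $(H^a+p_a^2-\lambda')j_av_n\to0$ in $\cH^{-1}$. On the fibres with large $p_a^2$ the vectors $j_av_n$ tend to zero in $\cH^1$. On the remaining fibres we use the induction hypothesis. Hence the lower limit of the sum is non-negative, a contradiction.

\emph{The remaining steps.} The difference $\tilde A-A$ is a first order operator with bounded coefficients, so Lemma \ref{lem:norm} (i) holds for both operators. In \eqref{eq:Gw} it adds a term bounded by $C\|\jb x^{-1}\Theta w\|_1$. This is at most $CM+o(1)$, by \eqref{eq:elliptic} and \eqref{eq:Hw}. In Step 1 of the proof of Lemma \ref{lem:gain} we use in addition
\[
\Big|\frac1{|y-\mathbf r_l|}-\frac1{|y|}\Big|\le\frac{|\mathbf r_l|}{|y|\,|y-\mathbf r_l|},
\]
which leads to the same effective potential $U$ as for an atom of charge $Z$. Nothing else in Sections \ref{sec:setup}--\ref{sec:main} changes.
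\end{proof}

\end{document}
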